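\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,array,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Exc}{\mathrm{Exc}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{On the Hausdorff dimension of singular matrices on Cantor sets}
\author{Claude}
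\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for all large $n$, the singular $n\times n$ matrices with entries in the middle third Cantor set form a set of Hausdorff dimension exactly $n^2\log 2/\log 3-n/2$. More generally, for $m\times n$ matrices with entries in a homogeneous self-similar set of dimension $s$ satisfying the open set condition, the dimension is $mns-\min\{mn/(m+n),\,sm,\,sn\}$, provided that $m$ and $n$ are large and comparable and their ratio stays away from a critical value. The proof combines height functions on the space of lattices with the sparseness of the frequencies at which a self-similar measure has large Fourier transform.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A matrix is singular if the constant in Dirichlet's theorem can be made arbitrarily small for it. This paper is about the size of the set of singular matrices whose entries are restricted to a Cantor set.

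\begin{defn}
A matrix $\theta\in\M_{m\times n}(\R)$ is \textbf{singular} if, for every $\e>0$ and all sufficiently large $Q$, the system
$$|\theta q+p|^m\le \e/Q,\qquad |q|^n\le Q$$
has a solution $(p,q)\in\Z^m\times(\Z^n\setminus\{0\})$. We write $\Sing_{m,n}$ for the set of such matrices.
\end{defn}

For $(m,n)\ne(1,1)$, the set $\Sing_{m,n}$ has Hausdorff codimension $mn/(m+n)$. This is due to Cheung \cite{Cheung} for pairs and to Cheung and Chevallier \cite{CC} for vectors. For matrices, the upper bound on the dimension is due to Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{KKLM}, and the lower bound to Das, Fishman, Simmons and Urba\'nski \cite{DFSU}. See Yang and Zhu \cite{YZ} for weighted vectors.

Much less is known on fractals. Bugeaud, Cheung and Chevallier \cite[Problem 6]{BCC} asked for the dimension of the set of singular pairs with entries in the middle third Cantor set. Khalil \cite{Khalil} bounded the dimension of singular vectors on self-similar sets from above, in terms of Frostman exponents of projections. Aggarwal and Ghosh \cite{AG} obtained upper bounds for matrices, with weights, on products of homogeneous self-similar sets. Lower bounds for totally irrational singular vectors were found by Schleischitz \cite{Sch} and by Kim and Park \cite{KP}, and they are far from the upper bounds. We know of no pair $(m,n)\neq(1,1)$ for which the Hausdorff dimension over the middle third Cantor set has been computed. Our main theorem computes it when $m$ and $n$ are large.

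\begin{thm}\label{main}
Let $C\subset\R$ be the limit set of an iterated function system $\{x\mapsto x/b+e:e\in E\}$, $b>1$, satisfying the open set condition. Assume that $s=\dim_H C\in(0,1)$, and put
$$\Kcal=\M_{m\times n}(C),\qquad \kappa=\frac{\max\{m,n\}}{m+n}.$$
For every $0<\e<1/2$ there is $N=N(C,\e)$ such that the following hold whenever $m+n\ge N$ and $\kappa\le1-\e$.
\begin{enumerate}
\item If $\kappa\le s-\e$, then
$$\dim_H(\Sing_{m,n}\cap\Kcal)=mns-\frac{mn}{m+n}.$$
\item If $\kappa\ge\max\{s,1/2\}+\e$, then
$$\dim_H(\Sing_{m,n}\cap\Kcal)=mns-s\min\{m,n\}.$$
\item In all cases, $\dim_H(\Sing_{m,n}\cap\Kcal)\le mns-(1-\e)\min\{\frac{mn}{m+n},sm,sn\}$.
\end{enumerate}
\end{thm}

\begin{cor}
For all sufficiently large $n$, the set of singular $n\times n$ matrices with entries in the middle third Cantor set has Hausdorff dimension
$$n^2\,\frac{\log2}{\log3}-\frac n2 .$$
\end{cor}

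The lower bound in (1) holds in an explicit range. For the middle third Cantor set this range contains all $m=n\ge4$.

\begin{thm}\label{lower}
Let $C$ and $\Kcal$ be as above. If $m\ge n$, $\lfloor n/2\rfloor s>1$ and $(m+n-1)s>m$, then $\dim_H(\Sing_{m,n}\cap\Kcal)\ge mns-mn/(m+n)$.
\end{thm}

\begin{rem}
Parts (1) and (2) are the two cases of the formula
$$\dim_H(\Sing_{m,n}\cap\Kcal)=\max\{\dim_H\Kcal+\dim_H\Sing_{m,n}-mn,\ \ mns-s\min\{m,n\}\}.$$
The first term is the dimension of a transverse intersection. The second is the dimension of the set of $\theta\in\Kcal$ whose rows or columns satisfy an integer relation modulo $1$. For the middle third Cantor set and $m\ge n$, the transition occurs at $m/n=\log2/\log(3/2)=1.709\ldots$. The formula has the same shape as the conjecture of Bugeaud and Durand \cite{BD} on well approximable points of that set.
\end{rem}

Table \ref{tab} compares Theorem \ref{main} with \cite{AG}, in the case of equal weights. The constants in \cite{AG} are not explicit for $m,n\ge2$. Their first critical exponent is at most $ms$, as one sees by testing on $(-x,1,0,\dots,0)$ with $x\in C^m$. Hence the codimension obtained there is at most $s\,mn/(m+n)$.

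\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Range} & \textbf{Existing lower bound} & \textbf{New (exact value)}\\ \hline
$\kappa\le s-\e$ & positive, at most $s\frac{mn}{m+n}$ & $\frac{mn}{m+n}$\\ \hline
$\kappa\ge\max\{s,\frac12\}+\e$ & positive, at most $s\frac{mn}{m+n}$ & $s\min\{m,n\}$\\ \hline
\end{tabular}
\medskip
\caption{Hausdorff codimension of $\Sing_{m,n}\cap\Kcal$ in $\Kcal$, for large comparable $m,n$.}
\label{tab}
\end{table}

\begin{rem}
We treat equal weights only, and the upper bound needs both $m$ and $n$ to be large. In particular, we do not settle the case of pairs in \cite[Problem 6]{BCC}. Near $\kappa=\max\{s,1/2\}$ we determine the codimension only up to a factor $1+o(1)$.
\end{rem}

\begin{rem}
The proof starts from Dani's correspondence \cite{Dani} and the height functions of \cite{EMM,KKLM}, as do \cite{Khalil,AG}. A lattice vector $(p,q)$ shrinks under the diagonal flow as long as every row of $\theta$ is close to a hyperplane orthogonal to $q$. For a worst direction $q$ this condition has codimension $ms$ in $\Kcal$, while for a typical direction it has codimension $m$. A contraction inequality that holds uniformly over all lattices sees only the worst direction.

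We therefore follow an orbit backwards in steps of variable length. By a theorem of Kaufman and Tsujii, the bad directions are very sparse when $n$ is large. A vector pointing in such a direction is thus nearly determined by the digits of $\theta$ long before it becomes short, and this compensates for its smaller codimension (Section \ref{sec:height}). The argument stops working for a sparse set of integer vectors $q$, which are nearly determined from the start. For these we show that the codimension due to $q$ and the codimension due to the earlier part of the orbit add up (Section \ref{sec:structured}). The lower bound is a separate construction (Section \ref{sec:lower}). Fourier analysis of Cantor measures has been used in a different way to count rational points; see \cite{CVY}.
\end{rem}

\section{Notation}

Throughout,
$$d=m+n,\qquad c=\frac{mn}{d}.$$
Logarithms are to base $b$, and times are non-negative integers. Norms are Euclidean, $x^+=\max\{x,0\}$, and $\langle x\rangle$ is the distance from a vector $x$ to the integer lattice. Implied constants may depend on $C,m,n$ and fixed parameters, but not on times, vectors or lattices.

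\subsection{Digits}
Let $\omega_0,\omega_1,\dots$ be independent and uniformly distributed in $\M_{m\times n}(E)$, and put
$$\theta=\sum_{j\ge0}b^{-j}\omega_j,\qquad \theta_t=\sum_{j<t}b^{-j}\omega_j,\qquad\theta^{(t)}=b^t(\theta-\theta_t).$$
Let $\Fcal_t$ be the $\sigma$-algebra generated by $\omega_0,\dots,\omega_{t-1}$. The law of $\theta$ is $\mu=\nu^{\otimes mn}$, where $\nu$ is the natural measure on $C$. The matrix $\theta^{(t)}$ has law $\mu$ and is independent of $\Fcal_t$.

By \cite{Hut}, we have $\#E=b^s$ and $\nu([x-r,x+r])\asymp r^s$ for $x\in C$ and $r\le1$. Moreover, a ball of radius $b^{-t}$ meets $O(1)$ cylinders of level $t$. For real $\lambda\ne0$, $z\in\R$ and $\eta>0$,
\begin{equation}\label{frost}
\nu\{x:\langle\lambda x+z\rangle\le\eta\}\ll\big(\eta/\min\{1,|\lambda|\}\big)^s .
\end{equation}
For $|\lambda|>1$, this follows by conditioning on the first $\lfloor\log|\lambda|\rfloor$ digits. Covering by cylinders gives the following.

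\begin{lem}\label{cover}
Let $0\le x\le mns$, and let $Y_t\in\Fcal_t$ satisfy $\PP(Y_t)\ll t^{O(1)}b^{-xt}$. The set of $\theta$ with a digit sequence lying in infinitely many $Y_t$ has Hausdorff dimension at most $mns-x$.
\end{lem}

\subsection{Lattices}
Put
$$g_t=\begin{pmatrix}b^{nt/d}I_m&\\&b^{-mt/d}I_n\end{pmatrix},\qquad u(\theta)=\begin{pmatrix}I_m&\theta\\&I_n\end{pmatrix}.$$
Let $\Lambda$ be a unimodular lattice; outside Section \ref{sec:lower} we always take $\Lambda=\Z^d$. For a vector $v$ or a subgroup $V$ of $\Lambda$, write $v_t=g_tu(\theta_t)v$ and $V_t=g_tu(\theta_t)V$. These are $\Fcal_t$-measurable. Let $\lambda_1\le\dots\le\lambda_d$ denote successive minima. By \cite{Dani}, $\theta$ is singular if and only if $\lambda_1(g_tu(\theta_t)\Z^d)\to0$.

We identify a subgroup with the exterior product of a basis, so that $|V|$ is its covolume. For $r\le t$,
\begin{equation}\label{cocycle}
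|V_t|\asymp|g_{t-r}u(\theta^{(r)})V_r| .
\end{equation}
The norm of $g_t$ on $\bigwedge^l\R^d$ is $b^{w_lt}$, where
$$w_l=c\min\{l/m,\ (d-l)/n\}.$$
Let $\phi_l(t)=-\log\min|V_t|$, the minimum being over subgroups of rank $l$, with $\phi_0=\phi_d=0$. Minkowski's second theorem gives $b^{-\phi_l(t)}\asymp\lambda_1(\Lambda_t)\cdots\lambda_l(\Lambda_t)$ and
\begin{equation}\label{count}
\#\{v\in\Lambda:|v_t|\le R\}\ll\max_{0\le l\le d}R^lb^{\phi_l(t)}.
\end{equation}
We also use the inequality $|V\cap V'|\,|V+V'|\le|V|\,|V'|$ for primitive subgroups \cite[Lemma 5.6]{EMM}.

\subsection{Duality}
The dual of $\Lambda_t$ consists of the vectors
$$\big(b^{-nt/d}\xi,\ b^{mt/d}(\zeta-\theta_t^{\top}\xi)\big),\qquad(\xi,\zeta)\in\Lambda^*.$$
For $\Lambda=\Z^d$ this is, up to a signed permutation of coordinates, the lattice attached to $\theta^\top$. Thus transposition exchanges $m$ with $n$ and $\phi_l$ with $\phi_{d-l}$, and it preserves singularity.

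\section{The Critical Exponents}\label{sec:crit}

We first show that, for polynomials of bounded degree, the critical exponents for $\mu$ are at least $s$ times those for Lebesgue measure.

\begin{lem}\label{compare}
Let $\nu_1,\dots,\nu_N$ be probability measures on a bounded interval $I_0$, with $\nu_i(I)\le A|I|^s$ for all intervals $I$. Let $0<s'<s$. For every semialgebraic $S\subset I_0^N$,
$$(\nu_1\otimes\dots\otimes\nu_N)(S)\ll\mathrm{Leb}(S)^{s'},$$
where the constant depends only on $A,I_0,N,s,s'$ and the complexity of $S$.
\end{lem}

\begin{proof}
For $N=1$, the set $S$ is a union of $O(1)$ intervals and points. For $N>1$, the same is true of each fibre of $S$ over $I_0^{N-1}$. Let $S_j\subset I_0^{N-1}$ be the set of points whose fibre contains an interval of length $2^{-j}|I_0|$. By the Tarski--Seidenberg theorem, $S_j$ is semialgebraic of bounded complexity. Also $\mathrm{Leb}(S_j)\ll2^j\mathrm{Leb}(S)$. By induction, the measure of $S$ is
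$$\ll\sum_{j\ge0}2^{-js}\big(2^j\mathrm{Leb}(S)\big)^{s'}\ll\mathrm{Leb}(S)^{s'}.\qedhere$$
\end{proof}

\begin{prop}\label{crude}
Let $1\le l\le d-1$, let $V\in\bigwedge^l\R^d$ be non-zero and decomposable, and let $\tau\ge0$.
\begin{enumerate}
\item[(a)] If $0<\eta<s(|m-l|+1)$, then $\EE|g_\tau u(\theta)V|^{-\eta}\ll b^{-\eta w_l\tau}|V|^{-\eta}$.
\item[(b)] If $0<2\eta<s\min\{m,n\}$, then $\EE|g_\tau u(\theta)V|^{-\eta}\ll b^{-\eta(w_l-\eta/s)\tau}|V|^{-\eta}$.
\end{enumerate}
\end{prop}

\begin{proof}
By duality we may assume that $l\le m$, so $w_l=ln/d$. Normalise $|V|=1$. Choose a non-integer $p>\eta/s$, with $p<m-l+1$ in case (a) and $p<2\eta/s$ in case (b). Put $f(\theta)=|g_\tau u(\theta)V|$ and $I=\int_Qf^{-p}\,d\theta$, where $Q$ is a cube containing $\Kcal$. Take $s'<s$ with $ps'>\eta$. Lemma \ref{compare} gives $\mu\{f\le x\}\ll(x^pI)^{s'}$, and therefore
$$\EE f^{-\eta}\ll I^{\eta/p}.$$

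By \cite[Lemma 3.5]{KKLM}, $I\ll\int_{\mathrm{SO}(d)}|g_\tau oV|^{-p}\,do$. The last integral is a constant multiple of $\EE|g_\tau X_1\wedge\dots\wedge g_\tau X_l|^{-p}$, where the $X_i$ are independent standard Gaussian vectors. This covolume is the product of the distances $\Delta_i$ from $g_\tau X_i$ to the span of the preceding vectors.

Condition on $X_1,\dots,X_{i-1}$ and put $j=m-i+1$. Then $\Delta_i$ is the length of a Gaussian vector whose covariance is the form $|g_\tau\xi|^2$ restricted to a subspace of codimension $i-1$. At least $j$ eigenvalues of this form equal $b^{2n\tau/d}$, and the other $n$ are at least $b^{-2m\tau/d}$. So $\Delta_i$ stochastically dominates $b^{n\tau/d}|(Z,b^{-\tau}Z')|$, with $Z\in\R^j$ and $Z'\in\R^n$ standard Gaussian. Integrating first in $Z$ gives
$$\EE|(Z,b^{-\tau}Z')|^{-p}\ll b^{(p-j)^+\tau};$$
here we use that $p<j$ in case (a) and $p<n$ in case (b). Hence
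$$\log I\le-pw_l\tau+\tau\sum_{j=m-l+1}^m(p-j)^++O(1).$$
The sum vanishes in case (a). In case (b) it is at most $p^2/2\le p\eta/s$.
\end{proof}

\section{Resonant Directions}\label{sec:res}

We use the following theorem of Kaufman and Tsujii, as stated in \cite[Theorem 1.1]{MS}.

\begin{thm}\label{KT}
For every $\gamma>0$ there is $k\in\N$ such that, for all $R\ge1$, the set
$$\mathcal E(R)=\{x\in[-R,R]:|\widehat\nu(x)|\ge R^{-2/k}\}$$
can be covered by $O(R^\gamma)$ intervals of length $1$.
\end{thm}

In Sections \ref{sec:res}--\ref{sec:structured} we fix $0<\e<1/2$, put
$$\gamma=s\e^3/100,$$
and take $k$ from Theorem \ref{KT}. We assume that $\min\{m,n\}\ge\e d$ and that $d$ is large in terms of $C$ and $\e$. In particular,
$$c\ge\e d/2,\qquad k\le\gamma^2d .$$

\begin{defn}
Let $\rho\in\N$. A non-zero $q\in\R^n$ is \textbf{$\rho$-resonant} if some $\xi\in\R q$ with $b^{\rho-1}<|\xi|\le b^\rho$ has all but at most $2k$ coordinates in $\mathcal E(b^\rho)$. Every non-zero $q$ is declared $0$-resonant. Let $\rho(q,\tau)$ be the largest $\rho\le\tau$ for which $q$ is $\rho$-resonant. The set of \textbf{structured} vectors at time $t$ is
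$$\Scal_n(t)=\{q\in\Z^n\setminus\{0\}:|q|\le b^{\rho(q,t)}\}.$$
\end{defn}

The sets $\Scal_n(t)$ increase with $t$. We define $\Scal_m(t)\subset\Z^m$ in the same way.

\begin{lem}\label{sparse}
The $\rho$-resonant vectors of length at most $R$ can be covered by $O(b^{2\gamma d\rho})$ balls of radius $Rb^{-\rho}$. Consequently $\#\Scal_n(t)\ll b^{2\gamma dt}$.
\end{lem}

\begin{proof}
The vectors $\xi$ in the definition lie in $O(b^{(\gamma n+2k)\rho})$ unit cubes. Each cube determines the direction of $\pm q$ up to $O(b^{-\rho})$. Specifying the length of $q$ up to $Rb^{-\rho}$ contributes a further factor $b^\rho$. For the second claim, take $R=b^\rho$ and sum over $\rho\le t$.
\end{proof}

For $j\ge0$, $x\in\R$ and $z\in\R^m$, put
$$\psi_j(x)=1+b^j(1+b^j|x|)^{-2},\qquad\Psi_j(z)=\prod_{i=1}^m\psi_j(z_i).$$
To \emph{freeze} a row or column of $\theta$ means to condition on its entries.

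\begin{lem}\label{ball}
Let $(y,q)\in\R^m\times\R^n$ satisfy $q\ne0$ and $|(y,q)|\asymp1$. Let $\tau\ge1$, $\rho=\rho(q,\tau)$ and $\Delta=\max\{|y+\theta q|,b^{-\tau}|q|\}$. Then
\begin{equation}\label{ball1}
\EE\Delta^{-m}\ll\tau\,b^{m(1-s)\rho}.
\end{equation}
If at most $k$ rows and at most $k$ columns of $\theta$ are frozen, then
\begin{equation}\label{ball2}
\EE\Delta^{-m}\ll\tau\,b^{k\tau}\sum_{j=0}^\rho\EE\Psi_j(y+\theta q)\ll\tau\,b^{k\tau+m\rho}.
\end{equation}
\end{lem}

\begin{proof}
If $|q|$ is below a small constant, then $\Delta\gg1$ and there is nothing to prove. So assume that $|q|\asymp1$, and put $X_i=(y+\theta q)_i/|q|$. These variables are independent, so
\begin{equation}\label{layers}
\EE\Delta^{-m}\ll1+\sum_{j=0}^\tau\prod_{i=1}^mb^j\PP(|X_i|\le b^{-j}).
\end{equation}
We claim that, for each row $i$ that is not frozen,
\begin{equation}\label{row}
b^j\PP(|X_i|\le b^{-j})\ll\EE\psi_{\min\{j,\rho\}}(X_i).
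\end{equation}
This is clear for $j\le\rho$. Suppose that $\rho<j\le\tau$. If $b^\rho<|x|\le b^\tau$, then $q$ is not $\lceil\log|x|\rceil$-resonant. So at least $k$ unfrozen coordinates of $xq/|q|$ satisfy $|\widehat\nu|\le|x|^{-2/k}$, and $|\EE e^{2\pi\sqrt{-1}\,xX_i}|\le|x|^{-2}$.

Take Schwartz functions $f\ge\one_{[-1,1]}$ and $\tilde f$ such that the Fourier transform of $f$ is supported in $[-1,1]$ and that of $\tilde f$ equals $1$ on $[-1,1]$. Write $f_j(x)=b^jf(b^jx)$, and similarly $\tilde f_j$. The Fourier transform of $f_j-f_j*\tilde f_\rho$ is bounded and vanishes outside $b^\rho<|x|\le b^j$. Hence
$$b^j\PP(|X_i|\le b^{-j})\le\EE f_j(X_i)=\EE(f_j*\tilde f_\rho)(X_i)+O(1).$$
Since $|f_j*\tilde f_\rho|\ll\psi_\rho$, this proves \eqref{row}.

A frozen row contributes a factor at most $b^\tau$ to \eqref{layers}, and \eqref{ball2} follows. If nothing is frozen, then $\PP(|X_i|\le x)\ll x^s$. This gives $\EE\psi_j(X_i)\ll b^{(1-s)j}$, and \eqref{ball1} follows.
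\end{proof}

\begin{lem}\label{many}
If $q\in\Z^n$ has at least $k$ non-zero coordinates, then $\PP(\langle\theta q\rangle\le\eta)\ll\eta^{(1-\gamma)m}$ for all $\eta>0$.
\end{lem}

\begin{proof}
We may assume that $\eta\le1$. By the Fej\'er kernel and H\"older's inequality, the probability for one row is
$$\ll\eta\sum_{|j|\le1/\eta}\prod_i|\widehat\nu(jq_i)|\le\eta\max_{q_i\ne0}\sum_{|j|\le1/\eta}|\widehat\nu(jq_i)|^k.$$
Self-similarity gives $|\widehat\nu(bx)|\le|\widehat\nu(x)|$, so we may replace $q_i$ by a real number in $[1,b)$. By Theorem \ref{KT} with $R=b/\eta$, the last sum is then $\ll R^\gamma+R\cdot R^{-2}$.
\end{proof}

\section{Height Functions and Contraction}\label{sec:height}

The sequence
$$\beta_l=\min\{w_l/c,\ \gamma\},\qquad0\le l\le d,$$
is concave. It satisfies $\beta_l\le l/m$, $\beta_1=1/m$ and $\beta_{d-1}=1/n$. For a large constant $D$, define
$$h(t)=\max_{1\le l\le d-1}\frac{(\phi_l(t)-Dl(d-l))^+}{\beta_l},\qquad F(t)=ct+h(t).$$
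Thus $h$ is a logarithmic version of the height function of \cite{KKLM}, with the weights truncated at $\gamma$. It is invariant under transposition. We have $h(0)=0$ and $|h(t+1)-h(t)|\ll1$, and $h(t)\to\infty$ if $\theta$ is singular. When $h(t)>0$, let $l(t)$ be the least index attaining the maximum.

We treat two settings at once.
\begin{itemize}
\item \textbf{The coarse setting.} Put $\delta=4\gamma d$ and $\chi=1$. Let $J$ be a set of at most $k$ columns, and let $\Gcal_t$ be generated by $\Fcal_t$ and all the digits in these columns. Call $t$ a \emph{vector time} if $l(t)<\gamma m$, and a \emph{covector time} if $d-l(t)<\gamma n$.
\item \textbf{The sharp setting.} Assume that $\kappa\le s-\e$. Let $\delta>0$ be arbitrary, $\chi=1-\e/2$ and $\Gcal_t=\Fcal_t$. Call $t$ a \emph{vector time} if $l(t)=1$, and a \emph{covector time} if $l(t)=d-1$.
\end{itemize}

At a vector time choose, by a fixed rule, $v=(p,q)\in\Z^d$ with $|v_t|=\lambda_1(\Lambda_t)$. Minkowski's theorem gives $|v_t|\ll b^{-h(t)/m-D}$, with a constant independent of $D$. For large $D$ we therefore have
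\begin{equation}\label{short}
|v_t|\le b^{-h(t)/m}<1,\qquad|\theta q+p|\le b^{-F(t)/m},\qquad0<|q|\le b^{mt/d}.
\end{equation}
Put $T(q)=(d/m)\log|q|$. Call the vector time $t$ \emph{terminal} if
$$q\in\Scal_n(t)\quad\text{and}\quad T(q)\le\chi\lfloor F(t)/c\rfloor.$$
In the coarse setting the second condition is automatic. Terminal covector times are defined by transposition.

\begin{prop}\label{step}
In either setting one can choose $L,D,H$, with $\sum_{\tau\ge L}b^{-\delta\tau}\le1$, such that the following holds. For every non-terminal $t$ with $h(t)\ge H$ there is a time $\pi(t)\le t-L$, determined by $\omega_0,\dots,\omega_{t-1}$, such that for all $r<t$,
\begin{equation}\label{link}
\EE\big[\one_{\pi(t)=r}\,b^{F(t)-F(r)}\mid\Gcal_r\big]\le b^{\delta(t-r)}.
\end{equation}
These choices do not depend on $J$.
\end{prop}

\begin{proof}
We choose large constants in the order $L,D,L',H$. Since $h(t)\ll t$, the time $t$ is as large as we wish.

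\medskip\noindent\textbf{Step 1: neither vector nor covector times.}
Put $\pi(t)=r=t-L$. Let $l=l(t)$, and let $V$ attain $\phi_l(t)$. If $V'\ne V$ is primitive of rank $l$, then $V\cap V'$ has rank $l-j$ for some $j\ge1$. By the definition of $h$ and the concavity of $\beta$,
$$\phi_{l-j}(t)+\phi_{l+j}(t)\le2\phi_l(t)-2D.$$
Hence $|V'_t|\ge b^{2D}|V_t|$. If $D$ is large in terms of $L$, then $V$ is also the unique subgroup attaining $\phi_l(r)$. So $V$ is determined by $l$ and $\Fcal_r$. Moreover,
$$b^{F(t)-F(r)}\le b^{cL}(|V_r|/|V_t|)^{\eta},\qquad\eta=1/\beta_l.$$

We claim that $\EE[(|V_r|/|V_t|)^\eta\mid\Fcal_r]\ll b^{-cL}$. Since $\eta w_l\ge c$, this follows from Proposition \ref{crude}(a) whenever $\eta<s(|m-l|+1)$.

If $\beta_l<\gamma$, then we are in the sharp setting, so $s\ge1/2+\e$. By duality assume that $2\le l<\gamma m$. Then $\eta\le m/2<s(1-\gamma)m$, and (a) applies. If $\beta_l=\gamma$ and (a) does not apply, then $w_l\ge c-1/(\gamma s)$. Proposition \ref{crude}(b) then gives the claim, since $d$ is large.

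In the coarse setting we must also freeze the columns in $J$. If $X$ has rank at most $k$, then $u(X)$ has at most $k$ singular values greater than $1$. So changing $k$ columns of $\theta^{(r)}$ changes $|g_Lu(\theta^{(r)})V_r|$ by a factor $O(b^{kL})$. Resampling these columns, we see that the claim holds conditionally on $\Gcal_r$ with an extra factor $b^{kL/\gamma}\le b^{\gamma dL}$.

The implied constants in this step do not depend on $L$ or $D$. Summing over $l$ and taking $L$ large gives \eqref{link} for $t-r=L$.

\medskip
In the remaining steps $t-\pi(t)\ge L'>L$, and implied constants may depend on $D$ but not on $L'$ or $H$. It suffices to bound each contribution to \eqref{link} by
$$O\big((t-r)^{O(1)}b^{3\gamma d(t-r)}\big)\ \text{ (coarse)},\qquad O\big((t-r)^{O(1)}\big)\ \text{ (sharp)}.$$
We treat vector times. Covector times follow by transposition, which turns frozen columns into frozen rows; both are allowed in Lemma \ref{ball}.

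\medskip\noindent\textbf{Step 2: a stopping time.}
Suppose that $q\notin\Scal_n(t)$, and put
$$G_v(r)=h(r)+m\log|v_r|.$$
Then $G_v(t)\le0$ and $|G_v(r+1)-G_v(r)|\ll1$. Let $\Delta$ be as in Lemma \ref{ball}, for the vector $v_r/|v_r|$, the matrix $\theta^{(r)}$ and the time $t-r$. By \eqref{cocycle}, $|v_t|\asymp b^{n(t-r)/d}|v_r|\Delta$. Hence
\begin{equation}\label{key}
b^{F(t)-F(r)}\ll b^{-G_v(r)}\Delta^{-m}.
\end{equation}

Put $\alpha=m$ in the coarse setting and $\alpha=c$ in the sharp setting. Let $r_1$ be the largest time in $[0,t-L']$ with
$$G_v(r_1)\ge\alpha\,\rho(q,t-r_1).$$
Such a time exists, since $G_v(0)\ge m\log|q|>m\rho(q,t)$. Write $\tau=t-r_1$ and $\rho=\rho(q,\tau)$. In each case below we fix $r_1$ and $\rho$, and sum \eqref{key} over a set of candidates $v$ that is determined by $\Fcal_{r_1}$. In the sharp setting we will use
\begin{equation}\label{gap}
c-m(1-s)=m(s-m/d)\ge\e^2d>3\gamma d.
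\end{equation}

First suppose that $r_1=t-L'$, and put $\pi(t)=r_1$. Since $H$ is large, $|v_{r_1}|\le1$. So $g=\lfloor G_v(r_1)\rfloor$ satisfies $0\le g\le h(r_1)$ and $g\ge\alpha\rho-1$. By \eqref{count}, the number of $v$ with a given $g$ is
$$\ll\max_l b^{\beta_lh(r_1)-(l/m)(h(r_1)-g)}\le b^{\gamma g}.$$
Therefore $\sum_vb^{-G_v(r_1)}\ll b^{-(1-\gamma)\alpha\rho}$. In the coarse setting, \eqref{ball2} bounds the contribution by $O(\tau b^{k\tau+\gamma m\rho})$. In the sharp setting, \eqref{ball1} and \eqref{gap} bound it by $O(\tau)$. Summing over $\rho\le\tau$ gives the required estimates.

If instead $r_1<t-L'$, then the maximality of $r_1$ gives
\begin{equation}\label{level}
G_v(r_1)=\alpha\rho+O(1).
\end{equation}
We treat this case in the next two steps.

\medskip\noindent\textbf{Step 3: the coarse setting.}
Put $\pi(t)=r_1$ and $R=b^{\rho-h(r_1)/m}$. By \eqref{level}, a candidate has the form $v_{r_1}=R\cdot(y,q')$, where $|(y,q')|\asymp1$ and $q'$ is $\rho$-resonant. We have $\lambda_1(\Lambda_{r_1})\gg b^{-h(r_1)/m}$. So, for every value of $\theta^{(r_1)}$, the points $(y+\theta^{(r_1)}q',q')$ are bounded and $\gg b^{-\rho}$ apart.

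By Lemma \ref{sparse}, the vectors $q'$ lie in $O(b^{2\gamma d\rho})$ balls of radius $b^{-\rho}$. For $j\le\rho$, the function $\Psi_j$ varies by a bounded factor on a cube of side $b^{-\rho}$, and its integral over a bounded set is $O(1)$. Hence
$$\sum_v\Psi_j(y+\theta^{(r_1)}q')\ll b^{2\gamma d\rho+m\rho}.$$
The factor $b^{m\rho}$ is cancelled by $b^{-G_v(r_1)}$ in \eqref{key}. By \eqref{ball2}, the contribution is $O(\tau^2b^{k\tau+2\gamma d\rho})$, which suffices.

\medskip\noindent\textbf{Step 4: the sharp setting.}
Since $|q|>b^\rho$, we have $G_v(r_1)\ge m\rho-m^2r_1/d$. Together with \eqref{level}, this gives $r_1\ge\rho-O(1)$. Put $r_0=(r_1-\rho)^+$, so that $r_1-r_0=\rho+O(1)$. Let $\pi(t)=r_0$ if $F(r_0)>F(r_1)$, and $\pi(t)=r_1$ otherwise.

A candidate satisfies $|v_{r_1}|\ll R:=b^{(c\rho-h(r_1))/m}$. The last $n$ coordinates of $v_{r_1}$ lie in one of $O(b^{2\gamma d\rho})$ balls of radius $Rb^{-\rho}$. If two candidates $v,v'$ correspond to the same ball, then applying $g_{r_0-r_1}$ shows that
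$$|(v-v')_{r_0}|\ll Rb^{-n\rho/d}=b^{-h(r_1)/m}.$$
By \eqref{count}, each ball corresponds to $O(\max_lb^{e_l})$ candidates, where $e_l=\phi_l(r_0)-lh(r_1)/m$.

If $\beta_l=w_l/c$, then
$$\phi_l(r_0)\le\phi_l(r_1)+w_l\rho+O(1)\le\beta_l(h(r_1)+c\rho)+O(1),$$
so $e_l\le\gamma c\rho+O(1)$. If $\beta_l=\gamma$, then $l/m\ge\gamma$, and
$$e_l\le\gamma(h(r_0)-h(r_1))+O(1)=\gamma(F(r_0)-F(r_1)+c\rho)+O(1).$$
The number of candidates is therefore
$$\ll b^{3\gamma d\rho+(F(r_0)-F(r_1))^+}.$$

By \eqref{key}, \eqref{level} and \eqref{ball1}, each candidate contributes $O(\tau b^{-c\rho+m(1-s)\rho})$ to the expectation of $b^{F(t)-F(r_1)}$ given $\Fcal_{r_1}$. We have $F(\pi(t))=F(r_1)+(F(r_0)-F(r_1))^+$. So, by \eqref{gap}, all the candidates together contribute $O(\tau)$ to the conditional expectation of $b^{F(t)-F(\pi(t))}$. A given $r=\pi(t)\le r_1$ arises from $O((t-r)^2)$ pairs $(r_1,\rho)$. Taking expectations given $\Fcal_r$ completes this case.

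\medskip\noindent\textbf{Step 5: structured, non-terminal times.}
These occur only in the sharp setting. Put $B=\lfloor F(t)/c\rfloor\ge t$ and $\pi(t)=r=\lceil\log|q|\rceil$. Then $r>\chi mB/d$, and \eqref{short} gives $t-r\ge nt/d-1\ge L'$. Moreover $q\in\Scal_n(B)$ and $\langle\theta q\rangle\le b^{-nB/d}$. Given $\Fcal_r$, the last event has probability $O(b^{-scB})$, by \eqref{frost}. Since $F(r)\ge cr$, the contribution to \eqref{link} is
$$\ll\sum_Bb^{(2\gamma d+c(1-s-\chi m/d))B}.$$
We have $1-s\le m/d-\e$, so $1-s-\chi m/d\le-\e/2$. The sum is thus $O(1)$.
\end{proof}

Write $r\preceq t$ if $r=\pi^i(t)$ for some $i\ge0$. This event belongs to $\Fcal_t$.

\begin{cor}\label{chain}
For $r\le t$, we have $\PP(r\preceq t\mid\Gcal_r)\le b^{F(r)-ct+2\delta(t-r)}$.
\end{cor}

\begin{proof}
Since $F(t)\ge ct$, it suffices to prove that
$$\EE[\one_{r\preceq t}\,b^{F(t)-F(r)}\mid\Gcal_r]\le b^{2\delta(t-r)}.$$
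This is clear for $t=r$. For $t>r$, split according to $\tau=t-\pi(t)$. By \eqref{link} and induction, the left side is at most $\sum_{\tau\ge L}b^{\delta\tau}b^{2\delta(t-\tau-r)}\le b^{2\delta(t-r)}$.
\end{proof}

\begin{defn}
A \textbf{$\chi$-deep pair} for $\theta$ is a pair $(q,B)$ with
$$q\in\Scal_n(B),\qquad T(q)\le\chi B,\qquad\langle\theta q\rangle\le b^{-nB/d}.$$
Let $\Exc(\chi)$ be the set of $\theta\in\Kcal$ such that $\theta$, or $\theta^\top$ with $m$ and $n$ exchanged, has $\chi$-deep pairs with arbitrarily large $B$.
\end{defn}

\begin{cor}\label{unstructured}
In either setting, $\dim_H\big((\Sing_{m,n}\cap\Kcal)\setminus\Exc(\chi)\big)\le mns-c+2\delta$, provided that the right side is non-negative. If it is negative, the set is empty.
\end{cor}

\begin{proof}
By \eqref{short}, a terminal time $t$ gives a $\chi$-deep pair with $B=\lfloor F(t)/c\rfloor\ge t$. So, for $\theta$ in this set, there is $t_0$ such that $\pi(t)$ is defined for all $t\ge t_0$. Then every $t\ge t_0$ satisfies $r\preceq t$ for some $r<t_0$. By Corollary \ref{chain}, this event has probability $O_{t_0}(b^{-(c-2\delta)t})$. It is thus a union of $O_{t_0}(b^{(mns-c+2\delta)t})$ cylinders of level $t$. Take the union over $t_0$.
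\end{proof}

\section{Structured Vectors}\label{sec:structured}

In this section $h$, $H$ and $\pi$ refer to the coarse setting. Fix constants $t_0$ and $C_0$.

\begin{lem}\label{double}
Let $q\in\Z^n\setminus\{0\}$ have at most $k$ non-zero coordinates, and let $T=\lfloor T(q)\rfloor$. Let $Y(q)\in\Fcal_T$ be the event that $h(t)\ge H$ for $t_0\le t\le T$, and that $|v_T|\le C_0$ for some primitive $v=(p,q)\in\Z^d$. Then
$$\PP(Y(q))\ll b^{-2scT+12\gamma dT}.$$
\end{lem}

\begin{proof}
Let $J$ be the support of $q$. On $Y(q)$ there is a primitive $v=(p,q)$ with
\begin{equation}\label{first}
|\theta q+p|\ll b^{-nT/d}.
\end{equation}
The existence of such a $v$ is a $\Gcal_0$-measurable event. By \eqref{frost}, it has probability $O(b^{-scT})$.

Starting from $T$, iterate $\pi$ until reaching a time $t$ that is terminal or less than $t_0$. By Corollary \ref{chain}, the case $t<t_0$ contributes $O(b^{-scT-cT+8\gamma dT})$, which suffices.

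For the other case, let $Y_{t,x}\in\Gcal_t$ be the event that a primitive $v$ satisfies \eqref{first}, that $t$ is terminal, and that $\lfloor\min\{F(t),cT\}\rfloor=x$. On this event,
$$\PP(t\preceq T\mid\Gcal_t)\ll b^{x-cT+8\gamma dT}.$$
We claim that
\begin{equation}\label{terminal}
\PP(Y_{t,x})\ll b^{-scT-sx+3\gamma dT}.
\end{equation}
Since $x\le cT$, the product of these two bounds is at most $b^{-2scT+11\gamma dT}$. Summing over $t$ and $x$ then proves the lemma. We prove \eqref{terminal} in three cases.

\medskip\noindent\textbf{Case 1: $t$ is a covector time.}
By the transpose of \eqref{short}, $\langle\theta^\top\xi\rangle\le b^{-x/n}$ for some $\xi\in\Scal_m(T)$. Apply \eqref{frost} to the columns outside $J$. Given $\Gcal_0$, each $\xi$ has probability $\ll b^{-sx(n-k)/n}\le b^{-sx+kT}$. Now use Lemma \ref{sparse}.

\medskip\noindent\textbf{Case 2: $t$ is a vector time, with vector $v'=(p',q')$, and $q'$ is not supported in $J$.}
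Here $q'\in\Scal_n(T)$ and $\langle\theta q'\rangle\le b^{-x/m}$. Apply \eqref{frost} to a column outside $J$ at which $q'$ is non-zero. Given $\Gcal_0$, each $q'$ has probability $O(b^{-sx})$. Again use Lemma \ref{sparse}.

\medskip\noindent\textbf{Case 3: as in Case 2, but $q'$ is supported in $J$.}
We have $|v_t|\ge b^{-mt/d}|q|\ge1>|v'_t|$, and $v$ is primitive. So $V=\Z v+\Z v'$ has rank two. Consider the Euclidean norms $N_r(w)=b^{-nr/d}|w_r|$. They satisfy $N_{r+1}\asymp N_r$, and $N_{r'}\ll N_r$ for $r'\ge r$. By \eqref{first} and \eqref{short},
$$N_T(v)\ll b^{-nT/d},\qquad N_T(v')\ll b^{-x/m}.$$
The second minimum of $V$ is at least $1$ for $N_0$ and is $O(1)$ for $N_T$. Hence it is $\asymp1$ for $N_r$, for some $r\le T$.

Take an $N_r$-reduced basis $(p_1,q_1),(p_2,q_2)$ of $V$, with norms $\asymp b^{-j}$ and $\asymp1$, where $0\le j\le T$ is an integer. The $q_i$ are supported in $J$ and have length $O(b^T)$. So there are $O((T+1)^2b^{2kT})$ choices of $(r,j,q_1,q_2)$. Fix one.

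The existence of a suitable $p_1$ is an $\Fcal_r$-measurable event, and it implies that $\langle\theta q_1\rangle\ll b^{-j}$. Its probability is therefore $O(b^{-msj})$. (If $q_1=0$, then $j=O(1)$.) Given $\Fcal_r$, there are $O(1)$ choices of $p_1,p_2$, and hence of $V$. Comparing the covolumes of $V$ for $N_T$ and $N_r$ gives
$$b^{-w_2(T-r)}|V_T|/|V_r|\ll b^{j-nT/d-x/m}.$$
By Markov's inequality and Proposition \ref{crude}(a), with $l=2$ and $\eta=s(m-2)$, this has conditional probability $O(b^{s(m-2)(j-nT/d-x/m)})$. The total probability for our choice of $(r,j,q_1,q_2)$ is thus
$$\ll b^{-s(m-2)(nT/d+x/m)}\le b^{-scT-sx+4T}.$$
Since $2k+4\le\gamma d$, this proves \eqref{terminal}.
\end{proof}

\begin{prop}\label{structured}
Let $0<a\le\min\{1,\ s/\kappa,\ 2s(1-\e)\}$. Suppose that either $\chi=1-\e/2$, or $\chi=1$ and $a\le1-\e$. Then
$$\dim_H(\Sing_{m,n}\cap\Exc(\chi))\le mns-ac.$$
\end{prop}

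\begin{proof}
By symmetry and countable stability, we may restrict to those $\theta$ that have $\chi$-deep pairs with arbitrarily large $B$ and satisfy $h(t)\ge H$ for all $t\ge t_0$. Let $(q,B)$ be such a pair, with $|\theta q+p|\le b^{-nB/d}$. Dividing $(p,q)$ by a common factor gives another $\chi$-deep pair, so we may assume that $(p,q)$ is primitive. If $|q|b^{-A}\ll b^{-nB/d}$, then
\begin{equation}\label{levelA}
\langle\theta_Aq\rangle\ll b^{-nB/d}.
\end{equation}
This event lies in $\Fcal_A$, and it implies in turn that $\langle\theta q\rangle\ll b^{-nB/d}$.

Suppose that $q$ has more than $k$ non-zero coordinates. Take $A=\lceil(m\chi+n)B/d\rceil$. By Lemmas \ref{sparse} and \ref{many}, the union of the events \eqref{levelA} over all such $q$ has probability $O(b^{-(c-3\gamma d)B})$. Our hypotheses give $a(m\chi+n)/d\le1-\e^2/2$. Since $\e^2c/2>3\gamma d$, this probability is $O(b^{-acA})$.

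Suppose that $q$ has at most $k$ non-zero coordinates. Put $T=\lfloor T(q)\rfloor\le B$ and $A=\lceil(mT+nB)/d\rceil\ge T$. The event $Y(q)$ holds, for a suitable $C_0$. Since $b^{-T}|q|\asymp b^{-nT/d}$, the bound \eqref{frost} shows that \eqref{levelA} has probability $O(b^{-sc(B-T)})$ given $\Fcal_T$. There are $O(b^{kT})$ vectors $q$ for each $T$. By Lemma \ref{double}, for fixed $T$ and $B$ we obtain an event in $\Fcal_A$ of probability
$$\ll b^{-sc(B+T)+13\gamma dT}.$$
Now
$$s(B+T)-a\,\frac{mT+nB}{d}=\Big(s-\frac{an}{d}\Big)(B-T)+(2s-a)T\ge2s\e T,$$
and $2s\e c>13\gamma d$. So this probability is also $O(b^{-acA})$.

In both cases $A\ge nB/d$, so each $A$ arises from $O(A^2)$ pairs $(T,B)$. The proposition follows from Lemma \ref{cover}.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

In this section we assume only the hypotheses of Theorem \ref{lower}. They imply that $d\ge8$. Fix $0<\delta<(d-1)s-m$. The first lemma uses a recurrent set of offsets, in the spirit of Moreira and Yoccoz \cite{MY}.

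\begin{lem}\label{slice}
There are a non-empty open cone $\mathcal U\subset\R^d$ and a constant $C_1$ such that, for all $w=(y,q)\in\mathcal U$ and $A\ge0$, we have $|q|\asymp|w|$ and
$$\PP\big(|w_A|\le C_1b^{-mA/d}|w|\big)\gg b^{-(m+\delta)A}.$$
\end{lem}

\begin{proof}
The measure $\nu^{\otimes\lfloor n/2\rfloor}$ has finite $1$-energy. So almost all of its projections to lines have $L^2$ densities \cite[Theorem 9.7]{Mattila}. A convolution of two $L^2$ functions is continuous. Hence, if $x$ has law $\nu^{\otimes n}$, there is $e_0\in\R^n\setminus\{0\}$ such that $x\cdot e_0$ has a continuous density $f$. Let $I$ be a compact interval containing all values of $x\cdot e_0$. Choose $0<\sigma<\max f$ with $16\sigma|I|\le1$.

Let $x_\ell$ be the truncation of $x$ to $\ell$ digits, and put $z'=b^\ell(z-x_\ell\cdot e_0)$. Self-similarity gives $f(z)=b^\ell\EE f(z')$. If $z'\in I$, then $|z-x\cdot e_0|\le b^{-\ell}|I|$. So, for large $\ell$, uniform continuity gives $b^\ell\PP(z'\in I)\le4|I|f(z)$ whenever $f(z)\ge\sigma$. For these $z$,
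$$f(z)\le8\sigma|I|f(z)+(\max f)\,b^\ell\,\PP(f(z')\ge2\sigma).$$
Thus, for a large fixed $\ell$,
$$\PP(f(z')\ge2\sigma)\ge\frac{\sigma b^{-\ell}}{2\max f}\ge b^{-(1+\delta/m)\ell}.$$

If $e_0$ is replaced by any $e$ in a small ball about it, then $f(z')\ge\sigma$ still holds with at least this probability. We can therefore iterate over blocks of $\ell$ digits. This shows that $|z-x\cdot e|\ll b^{-A}$ with probability $\gg b^{-(1+\delta/m)A}$, whenever $f(z)\ge\sigma$. Let $\mathcal U$ be the cone generated by the vectors $(y,e)$ with $e$ in this ball and $f(-y_i)>\sigma$ for all $i$. Apply the estimate to each row of $\theta$.
\end{proof}

We need quantitative non-divergence in the following form.

\begin{lem}\label{nondiv}
Let $\Lambda'$ be a unimodular lattice, $\tau\ge0$ and $0<\varrho\le1$. Suppose that $b^{w_l\tau}|V|\ge\varrho^{d-l}$ for all subgroups $V\subset\Lambda'$ of rank $l$, where $1\le l\le d-1$. Then $\lambda_d(g_\tau u(\theta)\Lambda')\ll1/\varrho$ with probability at least $1/2$.
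\end{lem}

\begin{proof}
We use Kleinbock's refinement \cite[Theorem 2.2]{Kl} of the estimate in \cite{KLW}. It concerns a continuous family of lattices parametrised by a Federer measure, such that the covolume of every subgroup is a $(C',\alpha')$-good function. If the covolume of every subgroup of rank $j$ has supremum at least $\varrho^j$ on the support of the measure in a ball, then $\lambda_1<x\varrho$ on a proportion $O(x^{\alpha'})$ of that ball.

The measure $\mu$ is Ahlfors regular, and hence Federer. Polynomials of bounded degree are uniformly good for $\mu$, by the Remez inequality and Lemma \ref{compare} applied to rescaled restrictions of $\mu$ to cubes. The squares of the covolumes are such polynomials. By Proposition \ref{crude}(a),
$$\sup_{\theta\in\Kcal}|g_\tau u(\theta)V|\gg b^{w_l\tau}|V|.$$
Primitive subgroups of rank $j$ of the dual lattice have the same covolumes as primitive subgroups of rank $d-j$ of the lattice. So the theorem applies to the duals of $g_\tau u(\theta)\Lambda'$, with a constant multiple of $\varrho$. Their first minima are $\gg\varrho$ with probability at least $1/2$, and the lemma follows.
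\end{proof}

\begin{prop}\label{block}
Let $H$ be large, and let $\Lambda$ be a unimodular lattice with $\lambda_d(\Lambda)\le b^H$. There are a time $B\asymp H$ and an event in $\Fcal_B$, of probability at least $b^{-(c+2\delta)B}$, on which
$$\lambda_1(\Lambda_B)\le b^{-2(H+1)},\qquad\lambda_d(\Lambda_B)\le b^{H+1}.$$
If also $\lambda_1(\Lambda)\le b^{-2H}$, then on this event $\lambda_1(\Lambda_t)\ll b^{-H/2}$ for all $0\le t\le B$.
\end{prop}

\begin{proof}
We choose a large constant $M'$, and then a much larger constant $M$. Constants in terms written $O(H)$ do not depend on $M$.

The covering radius of $\Lambda$ is $O(b^H)$, and $\lambda_1(\Lambda)\gg b^{-(d-1)H}$. So there is a primitive $w=(y,q)\in\Lambda\cap\mathcal U$ with $b^{-dH}\le|w|\ll b^H$. Put $A=\lceil MH\rceil$, and let $S\in\Fcal_A$ be the event of Lemma \ref{slice}. On $S$, for some constant $C_2$,
$$|w_t|\asymp b^{-mt/d}|w|\quad(t\le A),\qquad|w_t|\le C_2b^{nt/d-A}|w|\quad(t\ge A).$$
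Let $B$ be the largest integer with $C_2b^{nB/d-A}|w|\le b^{-2(H+1)}$. Then
\begin{equation}\label{AB}
B-A=mA/n+O(H),\qquad mA=cB+O(H).
\end{equation}
On $S$ we have $\lambda_1(\Lambda_t)\le b^{-2(H+1)}$ for $A\le t\le B$. If $\lambda_1(\Lambda)\le b^{-2H}$, then for $t\le A$ we also have
$$\lambda_1(\Lambda_t)\ll\min\{b^{-2H+nt/d},\ b^{H-mt/d}\}\le b^{-H/2},$$
since $m\ge n$. It remains to control $\lambda_d(\Lambda_B)$.

We first show that, on at least half of $S$,
\begin{equation}\label{minima}
\lambda_2(\Lambda_A)\ge b^{-mA/d+M'H},\qquad\lambda_d(\Lambda_A)\le b^{nA/d-M'H}.
\end{equation}
Note that $|y+\theta q|\le b^{-A+O(H)}$ on $S$.

If the first inequality fails, there is $w'=(y',q')\in\Lambda$, independent of $w$, with $|w'|\le b^{O(H)}$ and $|y'+\theta q'|\le b^{-A+O(H)}$. There are $b^{O(H)}$ choices for $w'$. We have $|u(\theta)(w\wedge w')|\ge b^{-O(H)}$, which forces $|q\wedge q'|\ge b^{-O(H)}$. So two columns of $\theta$ are determined by the others up to $b^{-A+O(H)}$. The total probability is at most $b^{-2msA+O(H)}$.

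If the second inequality fails, there is $(\xi,\zeta)\in\Lambda^*$ of length at most $b^{O(H)}$, with $|\zeta-\theta^\top\xi|\le b^{-A+O(H)}$ and $|\xi|\ge b^{-O(H)}$. There are $b^{O(H)}$ choices for it. Choose $i,j$ with $|\xi_i|$ and $|q_j|$ maximal, and condition on the entries of $\theta$ outside row $i$ and column $j$. The inequality for $q$ determines the entries of column $j$ outside row $i$. The inequality for $\xi$ then determines row $i$. Both determinations are up to $b^{-A+O(H)}$, so the total probability is at most $b^{-(d-1)sA+O(H)}$.

We have $2ms\ge(d-1)s>m+\delta$. So, for large $M$, both probabilities are $o(\PP(S))$. This proves the assertion about \eqref{minima}.

Now assume $S$ and \eqref{minima}, and let $V\subset\Lambda$ have rank $l$. Since $w$ is primitive, $\lambda_1(\Lambda_A)=|w_A|$. For $l=1$ we get
$$b^{w_1(B-A)}|V_A|\gg b^{nB/d-A}|w|\gg b^{-2H}.$$
For $2\le l\le m$, we have $w_l=ln/d$ and
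$$|V_A|\gg\lambda_1(\Lambda_A)\lambda_2(\Lambda_A)^{l-1}\gg b^{-lmA/d+(M'-d)H}.$$
For $m<l<d$, we have $w_l=(d-l)m/d$ and
$$|V_A|\gg\lambda_d(\Lambda_A)^{-(d-l)}\ge b^{-(d-l)nA/d+M'H}.$$
The constants in \eqref{AB} do not depend on $M'$. Since $m\ge n$, we can therefore choose $M'$ so that $b^{w_l(B-A)}|V_A|\ge1$ in the last two cases.

As $d\ge8$, Lemma \ref{nondiv} applies to $\Lambda_A$ with $\tau=B-A$ and $\varrho=b^{-H/2}$. Hence $\lambda_d(\Lambda_B)\le b^{H+1}$ on at least a quarter of $S$. By \eqref{AB}, this event has probability $\gg b^{-(m+\delta)A}$, which exceeds $b^{-(c+2\delta)B}$ by an arbitrarily large factor when $M$ and $H$ are large.
\end{proof}

\section{Final Proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Starting with $\Z^d$, apply Proposition \ref{block} repeatedly, with $H=H_0+j$ at stage $j$. This produces a tree of digit words. From the second stage on, the hypothesis $\lambda_1\le b^{-2H}$ holds. So $\lambda_1(\Lambda_t)\to0$ along every branch, and every branch codes a singular matrix in $\Kcal$.

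At each stage, divide the mass equally among the admissible words. A cylinder ending a stage at time $t$ then has mass at most $b^{-(mns-c-2\delta)t}$. Stage $j$ has length $\asymp H_0+j$, which is $o(t)$. Hence every cylinder of level $t$ has mass at most $b^{-(mns-c-2\delta)t+o(t)}$. A ball of radius $b^{-t}$ meets $O(1)$ such cylinders. The mass distribution principle gives dimension at least $mns-c-2\delta$. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Apply Corollary \ref{unstructured} in the sharp setting, and let $\delta\to0$. The singular matrices in $\Kcal$ outside $\Exc(1-\e/2)$ have dimension at most $mns-c$. Since $s\ge\kappa+\e\ge1/2+\e$, we have $2s(1-\e)\ge1$. So Proposition \ref{structured} applies with $a=1$, and gives the same bound inside $\Exc(1-\e/2)$. For the lower bound, transpose if necessary so that $m\ge n$. The hypotheses of Theorem \ref{lower} hold for large $d$.

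(2) Take $a=s/\kappa$. Then $a\le1-\e$, $a\le2s(1-\e)$ and $ac=s\min\{m,n\}$. Moreover $8\gamma d\le\e c$, so $c-8\gamma d\ge ac$. Corollary \ref{unstructured} in the coarse setting, with $J=\emptyset$, and Proposition \ref{structured} with $\chi=1$ give the upper bound $mns-ac$. Conversely, suppose that $m\ge n$. A matrix with two equal rows is singular, since its transpose annihilates a non-zero integer vector. Such matrices form a subset of $\Kcal$ of dimension $(m-1)ns$. If $m<n$, use two equal columns.

(3) Repeat the upper bound argument of (2) with $a=(1-\e)\min\{1,s/\kappa\}$. This value is admissible because $s/\kappa\le2s$.
\end{proof}

\end{document}
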